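\documentclass{amsart}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,linktocpage=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\D}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\Ld}{\Lambda}
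\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mean}[1]{\langle{#1}\rangle}
\allowdisplaybreaks

\title[The Signorini problem with Coulomb friction]{Optimal regularity for the Signorini problem with small Coulomb friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the static Signorini problem with Coulomb friction for an isotropic elastic body, which may be curved and inhomogeneous. For small friction coefficients, we prove in all dimensions that every weak solution is Lipschitz continuous up to the contact boundary. In particular, the stress and the contact pressure are locally bounded. The result is optimal: in three dimensions, for every small positive friction coefficient, there is a solution with smooth data that is not $C^1$.
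\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The Signorini problem with Coulomb friction}
Consider an elastic body occupying a bounded domain $\Omega\subset\R^n$, $n\ge2$. It may touch a rigid support along a relatively open portion $\Gamma$ of $\pa\Omega$ of class $C^{2,\al}$, $0<\al<1$, with outer unit normal $\nu$. The elasticity tensor is
$$
\bC\xi=\la(\tr\xi)I+\mu(\xi+\xi^\top),\quad \xi\in\R^{n\times n},
$$
where the Lam\'e moduli $\la,\mu\in C^{0,\al}(\overline\Omega)$ satisfy
\begin{equation}\label{eq:moduli}
\mu\ge\Ld_0^{-1},\quad n\la+2\mu\ge\Ld_0^{-1},\quad |\la|,\mu\le\Ld_0 .
\end{equation}
We are also given $f\in L^\infty(\Omega;\R^n)$ (\emph{the body force}), $g\in C^{1,\al}(\Gamma)$ (\emph{the gap}), and a Lipschitz function $\cF:\Gamma\to[0,\infty)$ (\emph{the friction coefficient}). The subscripts $\nu$ and $\tau$ indicate normal and tangential parts on $\Gamma$. The displacement $U$, the traction $R=(\bC\D U)\nu$, and the \emph{contact pressure} $p=-R_\nu$ are required to satisfy
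\begin{equation}\label{eq:strong}
\begin{aligned}
-\dv\bC\D U=f&\quad\text{in }\Omega,\\
U_\nu\le g,\quad p\ge0,\quad p\,(U_\nu-g)=0&\quad\text{on }\Gamma,\\
|R_\tau|\le\cF p,\quad R_\tau\cdot U_\tau=-\cF p\,|U_\tau|&\quad\text{on }\Gamma.
\end{aligned}
\end{equation}
Our results are local, so the conditions on $\pa\Omega\setminus\Gamma$ play no role.

Suppose that $U\in H^1(\Omega;\R^n)$ solves the first equation. For $\phi\in H^1(\Omega;\R^n)$ with compact support in $\Omega\cup\Gamma$, the quantity
$$
\cR(\phi)=\int_\Omega\bC\D U:\D\phi-f\cdot\phi
$$
depends only on the trace of $\phi$, and the pressure is the functional $p(\eta)=-\cR(\eta\nu)$.

\begin{definition}\label{def:weak}
Such a function $U$ is a \emph{weak solution} of \eqref{eq:strong} if $U_\nu\le g$ on $\Gamma$ and
\begin{equation}\label{eq:QVI}
\cR(\phi)+p\big(\cF(|U_\tau+\phi_\tau|-|U_\tau|)\big)\ge0
\end{equation}
for all $\phi$ as above with $U_\nu+\phi_\nu\le g$ on $\Gamma$.
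\end{definition}

When the traction is a locally bounded function, \eqref{eq:QVI} is equivalent to the boundary conditions in \eqref{eq:strong} holding almost everywhere.

For $\cF=0$ the regularity of solutions is well understood. Kinderlehrer \cite{Kin81} proved that they are $C^{1,\gamma}$ for some $\gamma>0$ in the plane, and Schumann \cite{Sch89} treated higher dimensions. For homogeneous bodies with flat $\Gamma$, the optimal exponent $\gamma=1/2$ was obtained by Andersson \cite{And16}, and by R\"uland and Shi \cite{RulShi21} in the presence of body forces. The corresponding scalar theorem is due to Athanasopoulos and Caffarelli \cite{AthCaf04}.

The problem with friction was formulated by Duvaut and Lions \cite{DuvLio76}. Since $p$ depends on $U$, it is a quasi-variational inequality with no underlying minimization principle. Existence for small $\cF$ was proved by Ne\v{c}as, Jaru\v{s}ek, and Haslinger \cite{NecJarHas80}, Jaru\v{s}ek \cite{Jar83}, and Eck and Jaru\v{s}ek \cite{EckJar98}; see also the monograph \cite{EckJarKrb05}. These works use tangential translations to gain fractional derivatives in $L^2$, enough to make the traction locally square integrable. In the plane, Ballard and Iurlano \cite{BalIur23} removed the smallness condition from the existence theorem for isotropic bodies, and a model punch problem is analyzed in detail in \cite{BalJar11}. Estimates of the translation type do not bound the stress, which would not follow even from $U\in H^2$. To the best of our knowledge, it has remained open whether weak solutions have bounded stresses, and what their optimal regularity is. We answer both questions for small friction coefficients.

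\subsection{Solutions as almost minimizers}
Our starting point is the method of Jeon and Petrosyan \cite{JeoPet22} for almost minimizers of the thin obstacle problem; see also \cite{Anz83,JeoPet21,JeoPetSVG20}. In this method the equation is never differentiated. One freezes the coefficients at a point and compares the function with its Signorini replacement at every scale. The resulting growth estimates are then combined according to whether the constraint is active.

To see how friction fits in, let $\Gamma$ be flat, $\la,\mu$ constant, $f=0$, $g=0$, and $\cF\le\delta$. The friction term in \eqref{eq:QVI} is at most $\delta p(|\phi_\tau|)$, and $p$ is controlled by the energy. It follows that
$$
(1-C\delta^2)\int_{B_r^+}\bC\D U:\D U\le\int_{B_r^+}\bC\D V:\D V
$$
for each admissible competitor $V$ in a half-ball. Thus $U$ is an almost minimizer of the frictionless problem, except that its gauge $C\delta^2$ does not tend to zero with $r$. The comparison argument then allows the gradient to grow by a fixed factor from one scale to the next. The main work is to exclude this growth.

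\subsection{Main results and structure of the paper}
We write
$$
\cN=\|U\|_{H^1(\Omega)}+\|f\|_{L^\infty(\Omega)}+\|g\|_{C^{1,\al}(\Gamma)}.
$$
In the next two theorems, $K$ is a compact subset of $\Omega\cup\Gamma$. The constants $C$ and $r_0$ depend only on $K$, $\Omega$, $\Gamma$, $\la$, $\mu$, the exponents, and the Lipschitz constant of $\cF$.

\begin{maintheorem}\label{mthm:I}
There is $\delta_0=\delta_0(n,\al,\Ld_0)>0$ such that, if $\cF\le\delta_0$, then every weak solution of \eqref{eq:strong} is locally Lipschitz in $\Omega\cup\Gamma$, and
$$
\|U\|_{L^\infty(K)}+\|\D U\|_{L^\infty(K)}+\|R\|_{L^\infty(K\cap\Gamma)}\le C\cN.
$$
\end{maintheorem}

More is true at the free boundary, where the body detaches from the support.

\begin{maintheorem}\label{mthm:II}
Let $0<\be<\min\{\al,1/2\}$. There is $\delta_1=\delta_1(n,\al,\be,\Ld_0)\in(0,\delta_0]$ with the following property. If $\cF\le\delta_1$, $U$ is a weak solution, and $x_0\in K\cap\Gamma$ lies in the closure of $\{U_\nu<g\}$, then for some matrix $\xi_0$ and all $0<r<r_0$,
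$$
\Big(r^{-n}\int_{\Omega\cap B_r(x_0)}|\D U-\xi_0|^2\Big)^{1/2}+r^{1-n}\int_{\Gamma\cap B_r(x_0)}p\le C\cN r^\be.
$$
\end{maintheorem}

Nevertheless, the Lipschitz regularity in Theorem~\ref{mthm:I} cannot be improved to $C^1$.

\begin{maintheorem}\label{mthm:III}
Let $n=3$, $\Omega=B_1^+$, $\Gamma=B_1'$, $g=0$, and let $\la,\mu$ be constants satisfying \eqref{eq:moduli}. For every sufficiently small constant $\cF>0$ there are $f\in C^\infty(\overline\Omega;\R^3)$ and a weak solution of \eqref{eq:strong} whose gradient has no limit at the origin.
\end{maintheorem}

Thus an arbitrarily small amount of friction lowers the optimal regularity from $C^{1,1/2}$ to $C^{0,1}$. We do not compute $\delta_0$, and we make no claim for large friction coefficients.

In the proof of Theorem~\ref{mthm:I}, comparison with frictionless solutions is enough where the body detaches or slides by a definite amount. The difficult points are those where it sticks. There we follow a linear approximation of the solution through the scales. This device comes from the work of Andersson, Lindgren, and Shahgholian \cite{AndLinSha13} and of Indrei, Minne, and Nurbekyan \cite{IndMinNur17} on scalar obstacle-type and semilinear equations. The new ingredient is Theorem~\ref{thm:mono}. Up to integrable errors, one linear combination of the entries of the approximation is conserved, while an explicit norm of its tangential block decreases towards small scales. The second fact comes from the dissipative sign of friction.

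The sections are arranged as follows.
\begin{itemize}
\item[-] Section~\ref{sec:frictionless} contains the growth estimates for the frictionless problem and its perturbations.
\item[-] In Section~\ref{sec:holder} we formulate the problem in a half-ball and prove H\"older regularity.
\item[-] In Section~\ref{sec:growth} we estimate the oscillation of the gradient, and treat points of detachment and of sliding.
\item[-] The monotonicity formula is proved in Section~\ref{sec:mono}, and the Lipschitz estimate in Section~\ref{sec:lip}.
\item[-] In Section~\ref{sec:curved} we return to curved bodies and prove Theorems~\ref{mthm:I} and \ref{mthm:II}.
\item[-] The example of Theorem~\ref{mthm:III} is constructed in Appendix~\ref{sec:example}.
\end{itemize}

\subsection{Notation}
For a vector $x$ we write $x'=x-x_ne_n$, and we identify $\{x_n=0\}$ with $\R^{n-1}$. For $x_0\in\R^{n-1}$, we let
$$
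B_r^+(x_0)=B_r(x_0)\cap\{x_n>0\},\qquad B_r'(x_0)=B_r(x_0)\cap\{x_n=0\}.
$$
The mean of $w$ over $B_r^+(x_0)$ is $\mean{w}_{x_0,r}$, and $\|w\|_{x_0,r}=\mean{|w|^2}_{x_0,r}^{1/2}$. The center is omitted when it is $0$. We put
$$
E(r,w)=\|\D w-\mean{\D w}_r\|_r .
$$
We denote by $V_r$ the space of scalar or vector functions in $H^1(B_r^+)$ that vanish on the spherical part of the boundary, with the norm
$$
\|\phi\|_{V_r}=r^{n/2}\|\D\phi\|_{L^2(B_r^+)} .
$$
For $\phi\in V_r$ we have $\|\,|\phi|\,\|_{V_r}\le\|\phi\|_{V_r}$ and
$$
\int_{B_r^+}|w||\D\phi|+\frac1r\int_{B_r^+}|w||\phi|\le C\|w\|_r\|\phi\|_{V_r},\qquad \int_{B_r'}|\phi|\le C\|\phi\|_{V_r}.
$$
For a constant matrix $H$,
\begin{equation}\label{eq:const}
\int_{B_r^+}H:\D\phi=-He_n\cdot\int_{B_r'}\phi.
\end{equation}
Finally, we fix $0\le\eta_1\in C_c^\infty(B_1)$, positive on $\overline{B_{1/2}}$, with $\int_{B_1'}\eta_1=1$. The functions $\eta_r=r^{1-n}\eta_1(\cdot/r)$ satisfy $\int_{B_r'}\eta_r=1$ and $\|\eta_r\|_{V_r}\le C$.

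%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Almost frictionless solutions}\label{sec:frictionless}

In this section $\la,\mu$ are constants satisfying \eqref{eq:moduli}, $\cL v=\dv\bC\D v$, and $C=C(n,\Ld_0)$. Our goal is Proposition~\ref{prop:compare}.

\begin{definition}
A function $w\in H^1(B_r^+;\R^n)$ has the \emph{almost Signorini property with defect $\gamma\ge0$} in $B_r^+$ if $w_n\ge0$ on $B_r'$ and, for some constant matrix $H$,
\begin{equation}\label{eq:defect}
\int_{B_r^+}(\bC\D w+H):\D\phi\ge-\gamma\|\phi\|_{V_r}
\end{equation}
for all $\phi\in V_r$ with $w_n+\phi_n\ge0$ on $B_r'$. If this holds with $\gamma=0$ and $H=0$, we call $w$ a \emph{frictionless solution}.
\end{definition}

The first estimate is known \cite{And16,RulShi21}. To cover the whole range \eqref{eq:moduli}, we recall the reduction to the scalar problem, which goes back to \cite{Sch89}.

\begin{proposition}\label{prop:known}
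If $v$ is a frictionless solution in $B_1^+$, then $\|v\|_{C^{1,1/2}(B_{1/2}^+)}\le C\|v\|_{H^1(B_1^+)}$.
\end{proposition}

\begin{proof}
Let $S=\bC\D v$. Then $\cL v=0$ in $B_1^+$ and $S_{in}=0$ on $B_1'$ for $i<n$. We first use only these linear conditions, and suppose that $v$ is smooth up to $B_1'$. Since $\dv v$ is harmonic, so are
$$
Y=2\mu v_n+(\la+\mu)x_n\dv v,\qquad Z=\pa_nY-(\la+2\mu)\dv v.
$$
On $B_1'$ we have $\pa_nZ=\pa_nS_{nn}=-\sum_{i<n}\pa_iS_{in}=0$. Hence
$$
h=(\la+\mu)Y+\mu\int_0^{x_n}Z(x',s)\,ds
$$
is harmonic, and a direct computation gives
\begin{equation}\label{eq:h}
h=2\mu(\la+\mu)v_n,\qquad \pa_nh=(\la+2\mu)S_{nn}\qquad\text{on }B_1'.
\end{equation}
Caccioppoli's inequality bounds $x_n\D\dv v$ in $L^2$, and the even reflection of $Z$ is harmonic. Therefore $\|h\|_{H^1(B_{3/4}^+)}\le C\|v\|_{H^1(B_{7/8}^+)}$. Mollification in $x'$ preserves the linear conditions and makes $v$ smooth up to the flat boundary. So this bound, and the weak form of \eqref{eq:h}, hold in general.

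By \eqref{eq:h}, $h$ solves the scalar thin obstacle problem in $B_{3/4}^+$: it is harmonic, and $h\ge0$, $\pa_nh\le0$, $h\,\pa_nh=0$ on $B_{3/4}'$ in the variational sense. For such functions, $\|h\|_{C^{1,1/2}(B_{2/3}^+)}\le C\|h\|_{L^2(B_{3/4}^+)}$; see \cite{AthCaf04} or \cite[Chapter~9]{PetShaUra12}. This bounds $v_n$ in $C^{1,1/2}(B'_{2/3})$. We conclude by the Schauder estimates for the Lam\'e system with prescribed normal displacement and tangential traction \cite{ADN64}.
\end{proof}

\begin{proposition}\label{prop:osc}
If $v$ has the almost Signorini property with defect $0$ in $B_1^+$, then
$$
[\D v]_{C^{0,1/2}(B_{1/8}^+)}\le CE(1,v).
$$
\end{proposition}

\begin{proof}
The map $a\mapsto\bC(a\otimes e_n)e_n=\mu a+(\la+\mu)a_ne_n$ is invertible. By \eqref{eq:const}, adding a suitable $x_na$ to $v$ reduces us to $H=0$, and it changes neither side of the claim. Write $E=E(1,v)$. Let $\ell$ be the affine function with the same mean and mean gradient as $v$, so that $\|v-\ell\|_{H^1(B_1^+)}\le CE$.

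\medskip\noindent\emph{Case 1.} Suppose that $v_n$ and $(\bC\D v)_{nn}$ both vanish at some $y\in B_{1/4}'$. The tangential gradient of $v_n$ vanishes at this minimum point. Hence the first-order Taylor polynomial of $v$ at $y$ has zero traction and zero normal component on $B_1'$. Subtracting it, we may assume that $v(y)=0$ and $\D v(y)=0$. By interpolation and Proposition~\ref{prop:known}, for every $\e>0$,
$$
\|\ell\|_{H^1(B_1^+)}\le C\|v-\ell\|_{C^1(B_{1/2}^+)}\le\e[\D v]_{C^{0,1/2}(B_{1/2}^+)}+C_\e E\le C\e\|v\|_{H^1(B_1^+)}+C_\e E.
$$
For small $\e$ this gives $\|v\|_{H^1(B_1^+)}\le CE$, and Proposition~\ref{prop:known} yields the claim.

\medskip\noindent\emph{Case 2.} Otherwise, the disjoint relatively open sets $\{v_n>0\}$ and $\{(\bC\D v)_{nn}<0\}$ cover $B_{1/4}'$, so one of them contains it. Then either the whole traction of $v$ vanishes on $B_{1/4}'$, or $v_n$ and the tangential traction do. Testing with $\eta_{1/4}e_i$ shows that each component of the traction that vanishes for $v$ is bounded by $CE$ for $\ell$. In the second alternative, the trace inequality also gives $\|\ell_n\|_{L^2(B_{1/4}')}\le CE$. Thus $v-\ell$ solves a linear boundary value problem for $\cL$ with affine boundary data of size at most $CE$. Linear theory \cite{ADN64} gives $|D^2v|\le CE$ in $B_{1/8}^+$.
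\end{proof}

\begin{proposition}\label{prop:compare}
If $w$ has the almost Signorini property with defect $\gamma$ in $B_r^+$, then for $0<\rho\le r$,
\begin{align}
\|\D w\|_\rho&\le C\|\D w\|_r+C(r/\rho)^{n/2}\gamma,\label{eq:comp-M}\\
E(\rho,w)&\le C(\rho/r)^{1/2}E(r,w)+C(r/\rho)^{n/2}\gamma.\label{eq:comp-E}
\end{align}
\end{proposition}

\begin{proof}
Let $v$ be the Signorini replacement of $w$. It minimizes $\int_{B_r^+}\frac12\bC\D v:\D v+H:\D v$ among $v\in w+V_r$ with $v_n\ge0$ on $B_r'$, and so it has defect $0$. Add \eqref{eq:defect} for $w$ with $\phi=v-w$ to \eqref{eq:defect} for $v$ with $\phi=w-v$. By Korn's inequality in $V_r$,
$$
\int_{B_r^+}|\D(v-w)|^2\le C\gamma\|v-w\|_{V_r},\quad\text{that is,}\quad\|\D(v-w)\|_r\le C\gamma.
$$
The rescaled Proposition~\ref{prop:osc} gives \eqref{eq:comp-M} and \eqref{eq:comp-E} for $v$, with $\gamma=0$, when $\rho\le r/8$. For $\rho>r/8$ they are trivial. The estimates for $w$ follow from the triangle inequality.
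\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{H\"older regularity}\label{sec:holder}

We now introduce the class of problems in $B_1^+$ that results from flattening $\Gamma$ (see Section~\ref{sec:curved}), and prove a first growth estimate for it.

\subsection{The problem in a half-ball}
For $u\in H^1(B_1^+;\R^n)$ and $\phi,\eta\in V_1$, set
\begin{equation}\label{eq:structure}
S=\big[\bC(x)(\D u\,N)\big]N^\top+\cB u+G,\qquad
\cR(\phi)=\int_{B_1^+}S:\D\phi+F\cdot\phi,\qquad p(\eta)=\cR(\eta e_n).
\end{equation}
Here $N(x)$ and $G(x)$ are matrices, and $\cB(x)$ is a linear map from vectors to matrices. We assume the following, for some $\Ld\ge1$ and $\delta\in(0,1]$:
\begin{itemize}
\item[-] the $C^{0,\al}(\overline{B_1^+})$ norms of $\la,\mu,N,N^{-1},\cB,G$ are at most $\Ld$;
\item[-] $\mu\ge1/\Ld$, $n\la+2\mu\ge1/\Ld$, and each $N(x)$ maps the upper half-space onto itself;
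\item[-] $\cF=\cF(x')$ has Lipschitz constant at most $\Ld$, and $0\le\cF\le\delta$;
\item[-] $|F|\le\Ld(1+|u|+|\D u|)$ and $\|u\|_{H^1(B_1^+)}\le\Ld$.
\end{itemize}

\begin{definition}\label{def:flat}
We call $u$ an \emph{equilibrium} if $u_n\ge0$ on $B_1'$ and
\begin{alignat}{2}
p(\eta)&\ge0&\quad&\text{for all $\eta\in V_1$ with $u_n+\eta\ge0$ on $B_1'$},\label{eq:sig}\\
|\cR(\phi')|&\le p(\cF|\phi'|)&&\text{for all }\phi\in V_1.\label{eq:cone}
\end{alignat}
An equilibrium is a \emph{solution} if also
\begin{equation}\label{eq:fric}
\cR(\phi')+p\big(\cF(|u'+\phi'|-|u'|)\big)\ge0\quad\text{for all }\phi\in V_1.
\end{equation}
It is \emph{centered} if $N(0)=I$.
\end{definition}

By \eqref{eq:sig}, $p(\eta)\le p(\tilde\eta)$ whenever $\eta\le\tilde\eta$ on $B_1'$. In particular, \eqref{eq:sig} and \eqref{eq:fric} imply \eqref{eq:cone}. For an equilibrium, $p$ and $\cR$ depend only on traces, and
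\begin{equation}\label{eq:admissible}
\cR(\phi)\ge\cR(\phi')\ge-\delta p(|\phi'|)\quad\text{if $u_n+\phi_n\ge0$ on $B_1'$}.
\end{equation}

From now on we fix
$$
0<\be<\min\{\al,1/2\},\qquad\sigma=\min\{\al-\be,1/4\}.
$$
\emph{In Sections~\ref{sec:holder}--\ref{sec:lip}, the positive constants $C,c$ depend only on $n,\al,\be,\Ld$. All statements are made for $\delta$ below a threshold that depends on the same quantities.}

As in \cite{JeoPetSVG20,JeoPet22}, a linear change of variables centers the problem at any point $x_0\in B_{3/4}'$. Let
\begin{equation}\label{eq:deskew}
u^{x_0}(x)=s_0^{-1}u\big(x_0+s_0N(x_0)x\big),\qquad s_0=1/(4\Ld).
\end{equation}
Transform the test functions in the same way, and divide $\cR$ by the constant Jacobian. The structure \eqref{eq:structure} is preserved, with $N(x_0)^{-1}N$ in place of $N$. So $u^{x_0}$ is a centered equilibrium (or solution) if $u$ is an equilibrium (or solution), with the same $\delta$ and with $\Ld$ replaced by some $C(n,\Ld)$. The change of variables maps $B_r^+$ onto a set between $B^+_{r/(4\Ld^2)}(x_0)$ and $B^+_{r/4}(x_0)$.

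\subsection{The growth estimate}
We work with the functional
$$
M(x_0,r)=1+\|u\|_{x_0,r}+\|\D u\|_{x_0,r},\qquad M(r)=M(0,r).
$$
Let $u$ be centered, $\bC_0=\bC(0)$, and $H_r=\cB(0)\mean{u}_r+G(0)$. The H\"older continuity of the coefficients and Poincar\'e's inequality give $\|S-\bC_0\D u-H_r\|_r\le Cr^\al M(r)$. Hence, for $\phi\in V_r$ and $r\le1$,
\begin{gather}
|\cR(\phi)|\le CM(r)\|\phi\|_{V_r},\label{eq:R-bound}\\
\Big|\cR(\phi)-\int_{B_r^+}(\bC_0\D u+H_r):\D\phi\Big|\le Cr^\al M(r)\|\phi\|_{V_r}.\label{eq:freeze0}
\end{gather}

\begin{theorem}\label{thm:holder}
Let $u$ be an equilibrium. For $x_0\in B_{3/4}'$ and $0<\rho\le r\le1/4$,
\begin{equation}\label{eq:morrey}
M(x_0,\rho)\le C(r/\rho)^\sigma M(x_0,r).
\end{equation}
Moreover, $\|u\|_{C^{0,1-\sigma}(B_{3/4}')}\le C$, and for $x,x_0\in B_{3/4}'$ with $|x-x_0|\le r\le1/8$,
\begin{equation}\label{eq:osc-u}
\|u-u(x_0)\|_{x_0,r}+|u(x)-u(x_0)|\le CrM(x_0,2r).
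\end{equation}
\end{theorem}

\begin{proof}
First let $u$ be centered. By \eqref{eq:admissible}, \eqref{eq:R-bound}, and \eqref{eq:freeze0}, $u$ has the almost Signorini property for $\bC_0$ in $B_r^+$ with defect $C(\delta+r^\al)M(r)$. Poincar\'e's inequality also gives $\|u\|_\rho\le|\mean{u}_r|+C(r/\rho)^{n/2}rM(r)$. Together with \eqref{eq:comp-M}, this yields
$$
M(\rho)\le C_0\big[1+(r/\rho)^{n/2}(\delta+r^\al)\big]M(r),\qquad0<\rho\le r\le1.
$$
Choose $\vartheta\in(0,1)$ with $2C_0\le\vartheta^{-\sigma}$, and then $\delta$ and $r_1$ with $\delta+r_1^\al\le\vartheta^{n/2}$. Then $M(\vartheta r)\le\vartheta^{-\sigma}M(r)$ for $r\le r_1$. Iteration gives $M(\rho)\le C(r/\rho)^\sigma M(r)$ for all $0<\rho\le r\le1$. Applying this to $u^{x_0}$ proves \eqref{eq:morrey}.

Next, $|\mean{u}_{x_0,\rho/2}-\mean{u}_{x_0,\rho}|\le C\rho M(x_0,\rho)$. By \eqref{eq:morrey}, the means converge to a limit $u(x_0)$, which agrees almost everywhere with the trace, and $\|u-u(x_0)\|_{x_0,r}\le CrM(x_0,r)$. Using this at $x$ and at $x_0$, with $B_r^+(x)\subset B_{2r}^+(x_0)$, we obtain \eqref{eq:osc-u}. The H\"older bound follows since $M(x_0,r)\le Cr^{-\sigma}$.
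\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Growth estimates for the gradient}\label{sec:growth}

In this section $u$ is a centered equilibrium and $0<r\le1/8$. We show that the oscillation of $\D u$ is controlled by a small multiple of the mean pressure. Set $H=\cB(0)u(0)+G(0)$ and
$$
\xi(r)=\mean{\D u}_r,\quad E(r)=E(r,u),\quad\mathbf t(r)=-(\bC_0\xi(r)+H)e_n,\quad P(r)=\mathbf t(r)\cdot e_n.
$$
By Theorem~\ref{thm:holder}, we have $|H|+\|u\|_r\le C$, $|H-H_r|\le Cr^{1-\sigma}$, and $r^\al M(r)\le Cr^\be$. So for $\phi,\eta\in V_r$, \eqref{eq:freeze0}, \eqref{eq:const}, and \eqref{eq:R-bound} give
\begin{gather}
\Big|\cR(\phi)-\int_{B_r^+}(\bC_0\D u+H):\D\phi\Big|\le Cr^\be\|\phi\|_{V_r},\label{eq:freeze}\\
\Big|\cR(\phi)-\mathbf t(r)\cdot\int_{B_r'}\phi\Big|\le C(E(r)+r^\be)\|\phi\|_{V_r},\label{eq:traction}\\
|p(\cF\eta)-\cF(0)p(\eta)|\le\Ld r\,p(|\eta|)\le Cr^\be\|\eta\|_{V_r}.\label{eq:freezeF}
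\end{gather}
Since $\be<1/2$, we can fix $\vartheta\in(0,1/2)$ such that $C\vartheta^{1/2}\le\vartheta^\be/4$ for the constant $C$ in \eqref{eq:comp-E}. Note that
\begin{equation}\label{eq:adjacent}
E(\rho)+|\xi(\rho)-\xi(r)|+|P(\rho)-P(r)|\le CE(r),\qquad\vartheta r\le\rho\le r.
\end{equation}

\begin{proposition}\label{prop:E}
With $P^+=\max\{P,0\}$, we have
\begin{gather}
E(r)\le C(\delta P^+(r)+r^\be),\qquad P(r)\ge-Cr^\be,\label{eq:E}\\
\Big|p(\eta)-P^+(r)\int_{B_r'}\eta\Big|\le C(\delta P^+(r)+r^\be)\|\eta\|_{V_r}\quad\text{for }\eta\in V_r.\label{eq:p}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{eq:admissible}, \eqref{eq:freeze}, and \eqref{eq:traction}, $u$ has defect $C\delta(|P(r)|+E(r))+Cr^\be$ in $B_r^+$. Put $r_k=\vartheta^k/8$, $E_k=E(r_k)$, and $P_k=|P(r_k)|$. For small $\delta$, \eqref{eq:comp-E} and \eqref{eq:adjacent} give
$$
E_{k+1}\le\tfrac12\vartheta^\be E_k+C_1\delta P_k+C_1r_k^\be,\qquad|P_{k+1}-P_k|\le C_1E_k.
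$$
Let $D_k=E_k-4C_1\delta P_k$. If $4C_1^2\delta\le\vartheta^\be/4$, then
$$
D_{k+1}\le\tfrac34\vartheta^\be E_k-3C_1\delta P_k+C_1r_k^\be\le\tfrac34\vartheta^\be D_k+C_1r_k^\be.
$$
Since $D_0\le C$, it follows that $D_k\le Cr_k^\be$. For $r_{k+1}\le r\le r_k$, \eqref{eq:adjacent} now gives $E_k\le C\delta(|P(r)|+E_k)+Cr^\be$, and so
$$
E(r)\le CE_k\le C(\delta|P(r)|+r^\be).
$$
By \eqref{eq:traction}, $0\le p(\eta_r)\le P(r)+C(\delta|P(r)|+r^\be)$. Hence $P(r)\ge-Cr^\be$, which proves \eqref{eq:E}. Inserting \eqref{eq:E} into \eqref{eq:traction} gives \eqref{eq:p}.
\end{proof}

The next estimate concerns points of detachment. It does not depend on the size of $u_n(0)$.

\begin{proposition}\label{prop:detach}
If $u_n(0)>0$, then there is a matrix $\xi_0$ such that
$$
\|\D u-\xi_0\|_r+|P(r)|+p(\eta_r)\le Cr^\be,\qquad M(r)\le C,\qquad0<r\le1/8.
$$
\end{proposition}

\begin{proof}
Since $u_n$ is continuous on $B_{3/4}'$, \eqref{eq:sig} gives $p(\eta_r)=0$ for all sufficiently small $r$. For these $r$, Proposition~\ref{prop:E} yields $|P(r)|\le Cr^\be$. In the notation of the previous proof, $m=\sup_kr_k^{-\be}P_k$ is therefore finite. On the other hand,
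$$
P_k\le P_{k+1}+C_1E_k\le P_{k+1}+C\delta P_k+Cr_k^\be,
$$
so that $m\le(\vartheta^\be+C\delta)m+C$. Hence $m\le C$ for small $\delta$. By Proposition~\ref{prop:E} and \eqref{eq:adjacent}, $E(r)+|P(r)|+p(\eta_r)\le Cr^\be$ for all $r\le1/8$. Summing \eqref{eq:adjacent} over the scales, we find $\xi_0$ with $|\xi_0|\le C$ and $|\xi(r)-\xi_0|\le Cr^\be$.
\end{proof}

At a sliding point the friction force has a nearly constant direction, and this improves the defect.

\begin{proposition}\label{prop:slide}
Let $u$ be a centered solution. If $|u'(0)|\ge\e sM(s)$ for some $0<s\le1/8$ and $0<\e\le1$, then
$$
M(r)\le C\e^{-1}M(s),\qquad0<r\le s.
$$
\end{proposition}

\begin{proof}
Let $a=u'(0)$, $e=a/|a|$, and $m(r)=\sup_{B_r'}|u'-a|/|a|$. By \eqref{eq:osc-u} and \eqref{eq:morrey}, since $\sigma\le1/4$,
\begin{equation}\label{eq:mM}
m(r)M(r)\le\frac{CrM(2r)M(r)}{\e sM(s)}\le C\e^{-1}(r/s)^{1/2}M(s),\qquad r\le s/2.
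\end{equation}
We have $\big|w/|w|-e\big|\le2|w-a|/|a|$ for $w\ne0$. So for smooth $\phi\in V_r$ and $t>0$, the convexity of the norm gives
$$
\frac{|u'+t\phi'|-|u'|}{t}\le e\cdot\phi+2\Big(m(r)+\frac{t|\phi'|}{|a|}\Big)|\phi'|\quad\text{on }B_r'.
$$
Using $t\phi$ in \eqref{eq:fric} and letting $t\to0$, we obtain
$$
\cR(\phi')\ge-p(\cF e\cdot\phi)-2\delta m(r)p(|\phi'|).
$$
By density this holds for all $\phi\in V_r$. If $u_n+\phi_n\ge0$ on $B_r'$, then \eqref{eq:admissible}, \eqref{eq:freezeF}, \eqref{eq:traction}, and \eqref{eq:R-bound} give
$$
\cR(\phi)+\cF(0)P(r)\int_{B_r'}e\cdot\phi\ge-C\big(\delta E(r)+m(r)M(r)+r^\be\big)\|\phi\|_{V_r}.
$$
By \eqref{eq:freeze} and \eqref{eq:const}, $u$ therefore has defect $C(\delta E(r)+m(r)M(r)+r^\be)$ in $B_r^+$, with the constant matrix $H-\cF(0)P(r)\,e\otimes e_n$. Now \eqref{eq:comp-E} and \eqref{eq:mM} imply
$$
E(\vartheta r)\le\tfrac12E(r)+C\e^{-1}(r/s)^{1/2}M(s)+Cr^\be,\qquad r\le s/2,
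$$
where the smallness of $\delta$ does not depend on $\e$. Thus $\sum_{k\ge0}E(\vartheta^ks/2)\le C\e^{-1}M(s)$. We conclude by \eqref{eq:adjacent} and the bound $\|u\|_r\le C$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A monotonicity formula in the contact set}\label{sec:mono}

Throughout this section $u$ is a centered equilibrium with
\begin{equation}\label{eq:contact}
u_n=0\quad\text{on }B_d'\quad\text{for some }0<d\le1/8,
\end{equation}
and $0<r\le d$. We write $\la,\mu$ for the values of the moduli at the origin, and $\cL=\dv\bC_0\D$. Set
$$
\kappa=\frac{\la+\mu}{\la+3\mu},\qquad\theta=\frac{n\kappa}{2+(n-2)\kappa}.
$$
Both numbers lie in $(0,1-c)$, and
\begin{equation}\label{eq:theta}
n\kappa\,\frac{1-\theta}{1-\kappa}=2\theta.
\end{equation}

\subsection{The linear approximation}
The fundamental solution of $-\cL$ is Kelvin's matrix
$$
\cK(x)=c_0\Big(\frac{|x|^{2-n}}{n-2}I+\kappa\frac{x\otimes x}{|x|^n}\Big),\qquad c_0=\frac{\la+3\mu}{2\mu(\la+2\mu)|\pa B_1|},
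$$
with $-\log|x|$ in place of $|x|^{2-n}/(n-2)$ if $n=2$. Let $T=\diag(T_0,t)$ be a block diagonal matrix, with $T_0\in\R^{(n-1)\times(n-1)}$ and $t\in\R$. Define the vector field $Z_T$ by $(Z_T)_j=-\sum_{i,k}T_{ik}\pa_k\cK_{ij}$. With $\hat x=x/|x|$, this reads
\begin{equation}\label{eq:Z}
Z_T(x)=\frac{c_0}{|x|^n}\Big[Tx-\kappa\big((\tr T)x+T^\top x-n(Tx\cdot\hat x)\hat x\big)\Big].
\end{equation}
The distribution $-\cL Z_T$ is $\phi\mapsto T:\D\phi(0)$.

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put
$$
\chi_r(x)=\chi(|x|/r),\qquad\psi_r=r\pa_r\chi_r\ge0,\qquad\omega_r=2c_0|x|^{-n}\psi_r .
$$
Let $W_{T,r}=\cL(\chi_rZ_T)-\cL Z_T$. This is a smooth field supported in $\{r/4\le|x|\le r/2\}$, and $|W_{T,r}|\le C|T|r^{-n-1}$. Since the compactly supported distribution $\cL(\chi_rZ_T)$ annihilates linear fields,
\begin{equation}\label{eq:reproduce}
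\int_{\R^n}W_{T,r}\cdot Xx=T:X\quad\text{for every matrix }X.
\end{equation}

We will use two symmetries. First, $Z_T(Jx)=JZ_T(x)$ for the reflection $Jx=x'-x_ne_n$. The same is true of $W_{T,r}$ and $\psi_rZ_T$. Hence the normal component and the tangential traction of $\psi_rZ_T$ vanish on $\{x_n=0\}$. Second, these fields are odd in $x$. It follows that their tangential components are odd in $x'$.

We define a block diagonal matrix $\Pi(r)=\diag(A(r),b(r))$ by
\begin{equation}\label{eq:Pi}
\Pi(r):T=2\int_{B_r^+}W_{T,r}\cdot u\quad\text{for all block diagonal }T.
\end{equation}
It is a smooth function of $r$. Let $\bar\xi(r)$ be the block diagonal part of $\xi(r)$.

\begin{lemma}\label{lem:Pi}
We have $|\Pi(r)-\bar\xi(r)|\le CE(r)$ and
\begin{equation}\label{eq:approx}
r^{-1}\|u-u(0)-\Pi(r)x\|_r+\|\D u-\Pi(r)\|_r\le C(\delta M(r)+1).
\end{equation}
In particular, $|\Pi(r)|\le CM(r)$ and $M(r)\le C(|\Pi(r)|+1)$.
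\end{lemma}

\begin{proof}
Let $a(r)+\xi(r)x$ have the same mean as $u$ on $B_r^+$. By \eqref{eq:contact} and the Poincar\'e and trace inequalities,
$$
r^{-1}\|u-a(r)-\xi(r)x\|_r+r^{-1}|a_n(r)|+\sum_{i<n}|\xi_{ni}(r)|\le CE(r).
$$
So, with $\zeta=(\xi(r)e_n)'$, we have $\|u-a(r)'-x_n\zeta-\bar\xi(r)x\|_r\le CrE(r)$. The tangential field $a(r)'+x_n\zeta$ contributes nothing to \eqref{eq:Pi}, by oddness in $x'$. The field $\bar\xi(r)x$ contributes $\bar\xi(r):T$, by \eqref{eq:reproduce} and reflection. This proves the first claim.

By \eqref{eq:E}, $E(r)\le C(\delta M(r)+1)$. Taking $\phi=\eta_re_i$, $i<n$, in \eqref{eq:traction} and \eqref{eq:cone}, and using \eqref{eq:R-bound}, we get the same bound for
$$
\mathbf t_i(r)=-\mu\big(\xi_{in}(r)+\xi_{ni}(r)\big)-H_{in},
$$
and hence for $\zeta$. Finally, $|a(\rho)-a(\rho/2)|\le C\rho E(\rho)$, and $a(\rho)\to u(0)$ as $\rho\to0$ by Theorem~\ref{thm:holder}. Therefore, by \eqref{eq:morrey},
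$$
|a(r)-u(0)|\le C\sum_{k\ge0}2^{-k}r\big(\delta M(2^{-k}r)+1\big)\le Cr(\delta M(r)+1).
$$
These bounds give \eqref{eq:approx}. The last assertion follows for small $\delta$, since $\|u\|_r\le C$.
\end{proof}

\begin{lemma}\label{lem:derivative}
For every block diagonal $T$,
\begin{equation}\label{eq:derivative}
\Big|r\frac{d\Pi}{dr}:T+\cR(2\psi_rZ_T)\Big|\le C|T|r^\be.
\end{equation}
\end{lemma}

\begin{proof}
Since $r\pa_rW_{T,r}=\cL(\psi_rZ_T)$, integration by parts gives
$$
r\frac{d\Pi}{dr}:T=2\int_{B_r^+}\cL(\psi_rZ_T)\cdot u=-2\int_{B_r^+}\bC_0\D u:\D(\psi_rZ_T).
$$
There is no boundary term, because the traction of $\psi_rZ_T$ on $B_r'$ is normal while $u_n=0$. By \eqref{eq:const} and oddness, $\int_{B_r^+}H:\D(\psi_rZ_T)=0$. We now apply \eqref{eq:freeze}, noting that $\|\psi_rZ_T\|_{V_r}\le C|T|$.
\end{proof}

\subsection{The conserved and the monotone quantity}
Let $I'$ be the identity on $\R^{n-1}$. By \eqref{eq:Z}, on $\{x_n=0\}$ we have
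\begin{equation}\label{eq:table}
2\psi_rZ_T=\omega_r\cdot
\begin{cases}
-\kappa x,&T=\diag(0,1),\\
x,&T=\diag(I',0),\\
(1+\kappa)T_0x,&T=\diag(T_0,0),\ T_0^\top=-T_0,\\
(1-\kappa)T_0x-\kappa(\tr T_0)x+n\kappa(T_0x\cdot\hat x)\hat x,&T=\diag(T_0,0),\ T_0^\top=T_0.
\end{cases}
\end{equation}
Let $A_s$ and $A_a$ be the symmetric and antisymmetric parts of $A=A(r)$. We define
$$
q(r)=b(r)+\kappa\tr A,\qquad
\Phi(r)=\Big(\frac{|A_a|^2}{1+\kappa}+\frac{1-\theta}{1-\kappa}\big(|A_s|^2+\kappa(\tr A)^2\big)\Big)^{1/2}.
$$
Clearly $c|A|\le\Phi\le C|A|$.

\begin{theorem}\label{thm:mono}
Assume \eqref{eq:contact}.
\begin{enumerate}
\item We have $|dq/dr|\le Cr^{\be-1}$.
\item There is $c_1=c_1(n,\Ld)>0$ with the following property. If $u$ is a solution, then $d\Phi/dr\ge-Cr^{\be-1}$ at every radius $r$ at which $A=A(r)\ne0$ and
\begin{equation}\label{eq:flat}
r^{-1}\|u'-Ax'\|_r+\|\D(u'-Ax')\|_r\le c_1|A|.
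\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
For $T=\diag(\kappa I',1)$ we have $\Pi:T=q$, and the trace of $\psi_rZ_T$ vanishes by \eqref{eq:table}. Thus (1) follows from \eqref{eq:derivative}.

For (2), fix $r$ and take $T=\diag(T_0,0)$ with
$$
T_0=\frac{A_a}{1+\kappa}+\frac{1-\theta}{1-\kappa}\big(A_s+\kappa(\tr A)I'\big),\quad\text{so that}\quad\Phi\frac{d\Phi}{dr}=\frac{d\Pi}{dr}:T.
$$
By \eqref{eq:table} and \eqref{eq:theta}, on $B_r'$,
$$
2\psi_rZ_T=\omega_r\Big(Ax+\theta\big[2(A_sx\cdot\hat x)\hat x-A_sx\big]\Big).
$$
The vector in square brackets is a reflection of $A_sx$ and has the same length. Hence $\phi=2\psi_rZ_T-\omega_ru'$ has a tangential trace, and
$$
|\phi|\le\omega_r\big(|u'-Ax'|+\theta|A_sx'|\big)\quad\text{on }B_r'.
$$
Testing \eqref{eq:fric} with $-\e\omega_ru'$, for small $\e>0$, gives $-\cR(\omega_ru')\ge p(\cF\omega_r|u'|)$. Estimating $\cR(\phi)$ by \eqref{eq:cone}, we arrive at
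\begin{equation}\label{eq:dissipation}
-\cR(2\psi_rZ_T)\ge p(\cF\eta),\qquad\eta=\omega_r\big(|Ax'|-\theta|A_sx'|-2|u'-Ax'|\big).
\end{equation}

The function $\eta$ need not be positive, but its integral is. Indeed, $A^\top A$ and $AA^\top$ are orthogonally conjugate and $\omega_r$ is radial, so $\int_{B_r'}\omega_r|A^\top x'|=\int_{B_r'}\omega_r|Ax'|$. The triangle inequality then gives $\int_{B_r'}\omega_r|A_sx'|\le\int_{B_r'}\omega_r|Ax'|$. By \eqref{eq:flat}, the $V_r$ norm of $\omega_r|u'-Ax'|$ is at most $Cc_1|A|$. For small $c_1$ we therefore have
$$
\int_{B_r'}\eta\ge(1-\theta)\int_{B_r'}\omega_r|Ax'|-Cc_1|A|\ge c|A|,\qquad\|\eta\|_{V_r}\le C|A|.
$$
Now \eqref{eq:p} gives, for small $\delta$,
$$
p(\eta)\ge(c-C\delta)P^+(r)|A|-Cr^\be|A|\ge-Cr^\be|A|.
$$
By \eqref{eq:freezeF}, also $p(\cF\eta)\ge-Cr^\be|A|$. Combining this with \eqref{eq:dissipation} and \eqref{eq:derivative}, we obtain $r\Phi\,d\Phi/dr\ge-Cr^\be|A|$, as claimed.
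\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Lipschitz regularity}\label{sec:lip}

We first bound the gradient inside the contact set. The monotonicity formula is used down to the scale at which sliding dominates, and Proposition~\ref{prop:slide} is used below that scale.

\begin{proposition}\label{prop:contact}
Let $u$ be a centered solution satisfying \eqref{eq:contact}. Then $M(r)\le CM(d)$ for $0<r\le d$.
\end{proposition}

\begin{proof}
Let $D=M(d)\ge1$. By Lemma~\ref{lem:Pi} and Theorem~\ref{thm:mono}(1), $\Phi(d)\le CD$ and $|q(r)|\le CD$. Since $b=q-\kappa\tr A$, Lemma~\ref{lem:Pi} gives
\begin{equation}\label{eq:MPhi}
M(r)\le C(\Phi(r)+D),\qquad0<r\le d.
\end{equation}
Let $0<\e\le1\le L$, and suppose that at some radius $r$
\begin{equation}\label{eq:regime}
|u'(0)|\le\e rM(r)\quad\text{and}\quad\Phi(r)\ge LD.
\end{equation}
By \eqref{eq:approx} and \eqref{eq:MPhi}, the left-hand side of \eqref{eq:flat} is then at most $C(\e+\delta+L^{-1})|A(r)|$. We fix $\e$ and $L$, and take $\delta$ small, so that \eqref{eq:regime} implies \eqref{eq:flat}.

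Let $s$ be the largest radius in $(0,d]$ with $|u'(0)|\ge\e sM(s)$, and let $s=0$ if there is none. The first condition in \eqref{eq:regime} holds on $(s,d)$. By Theorem~\ref{thm:mono}(2),
$$
\frac{d}{dr}\max\{\Phi(r),LD\}\ge-Cr^{\be-1}\quad\text{for a.e. }r\in(s,d).
$$
Hence $\Phi(r)\le\max\{\Phi(d),LD\}+C\le CD$ for all positive $r\in[s,d]$. By \eqref{eq:MPhi}, $M(r)\le CD$ for these $r$. If $s>0$, Proposition~\ref{prop:slide} gives $M(r)\le CM(s)\le CD$ for $r\le s$ as well.
\end{proof}

\begin{theorem}\label{thm:lip}
Let $u$ be a solution in the sense of Definition~\ref{def:flat}. Then $\|u\|_{W^{1,\infty}(B_{1/2}^+)}\le C$. Moreover, on $B_{1/2}'$ the functional $\cR$ is given by a function bounded by $C$.
\end{theorem}

\begin{proof}
We claim that
\begin{equation}\label{eq:M-bounded}
M(x_0,r)\le C\quad\text{for }x_0\in B_{1/2}',\ 0<r\le1/16.
\end{equation}
This is clear for $r=1/16$, so let $r<1/16$. Put
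$$
d=\min\big\{1/16,\ \dist(x_0,\{u_n>0\}\cap B_{3/4}')\big\}.
$$

\medskip\noindent\emph{Case 1.} If $r\ge d$, there is $y\in B_{3/4}'$ with $u_n(y)>0$ and $|y-x_0|<2r$. Proposition~\ref{prop:detach}, applied to $u^y$, gives $M(y,\rho)\le C$ for all $\rho\le1/4$. Hence $M(x_0,r)\le CM(y,3r)\le C$.

\medskip\noindent\emph{Case 2.} If $r<d$, then $u^{x_0}$ satisfies \eqref{eq:contact}. Proposition~\ref{prop:contact} gives $M(x_0,r)\le CM(x_0,d)$, and the right-hand side has already been bounded. This proves \eqref{eq:M-bounded}.

\medskip
In $B_1^+$, $u$ solves $\dv S=F$. This is a linear system whose principal part has $C^{0,\al}$ coefficients and satisfies the Legendre--Hadamard condition. The term $F$ can be written as a linear combination of $1$, $u$, and $\D u$ with bounded coefficients. For $x\in B_{1/2}^+$ with $x_n\le1/32$, the interior Schauder estimates \cite{Gia83}, applied in $B_{x_n}(x)$ to $u$ minus its mean, give
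$$
|u(x)|+|\D u(x)|\le CM(x',2x_n)\le C.
$$
For $x_n>1/32$ we use them in $B_{1/32}(x)$. Thus $S$ and $F$ are bounded in $B_{1/2}^+$, and $|\cR(\phi)|\le C\|\phi\|_{W^{1,1}}$ for $\phi\in V_{1/2}$. For $\phi\in C_c^\infty(B_{1/2}')$, apply this to $\phi(x')(1-x_n/\e)^+$ and let $\e\to0$. We obtain $|\cR(\phi)|\le C\int_{B_{1/2}'}|\phi|$, which is the last assertion.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Curved bodies}\label{sec:curved}

It remains to bring \eqref{eq:strong} to the form of Definition~\ref{def:flat}. Let $x_0\in\Gamma$. After a rigid motion, $x_0=0$ and $\Omega$ is locally $\{x_n>h(x')\}$, with $h\in C^{2,\al}$, $h(0)=0$, and $\D h(0)=0$. Let $\Psi(y)=y+h(y')e_n$, so that $\det D\Psi=1$. Choose a $C^{1,\al}$ field of rotations $O(y')$ with $O(0)=I$ and $O(y')e_n=-\nu(\Psi(y'))$. We regard $g$ and $\cF$ as functions of $y'$, and define $u$ by
$$
U\circ\Psi=O(u-ge_n).
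$$
On $\{y_n=0\}$ we have $u_n=g-U_\nu$ and $Ou'=U_\tau$. To a test function $\phi$ in the $y$ variables we associate $\tilde\phi=(O\phi)\circ\Psi^{-1}$.

The matrix $N=(D\Psi)^{-1}O$ maps the upper half-space onto itself, and $N(0)=I$. We have
\begin{equation}\label{eq:chain}
(\D U)\circ\Psi=O(\D u\,N)O^\top+\cB_1u+G_1,\qquad(\D\tilde\phi)\circ\Psi=O(\D\phi\,N)O^\top+\cB_1\phi,
\end{equation}
where $\cB_1\in C^{0,\al}$ depends only on $\Gamma$, and $\|G_1\|_{C^{0,\al}}\le C\|g\|_{C^{1,\al}}$. By isotropy, $\bC(OXO^\top):OYO^\top=\bC X:Y$. Therefore $\cR(\tilde\phi)$ has the form \eqref{eq:structure}, with
$$
\|\cB\|_{C^{0,\al}}\le C,\qquad\|G\|_{C^{0,\al}}\le C\cN,\qquad|F|\le C(\cN+|u|+|\D u|).
$$
Taking $\phi$ normal or tangential in \eqref{eq:QVI} gives \eqref{eq:sig} and \eqref{eq:fric}, respectively.

We may assume $\cN>0$, and we now replace $u$ by $u(s\,\cdot)/(sC_*\cN)$. This multiplies each of the following by a positive power of $s$: the H\"older seminorms of $\la,\mu,N,N^{-1}$, the Lipschitz constant of $\cF$, and the bounds for $\cB$ and $F$. Choose first $s$ small and then $C_*$ large. We obtain a centered solution in the sense of Definition~\ref{def:flat}, with $\Ld$ depending only on $n$ and $\Ld_0$. The choices of $s$ and $C_*$ are uniform for $x_0$ in a compact subset of $\Gamma$.

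\begin{proof}[Proof of Theorem~\ref{mthm:I}]
Take $\be=\al/4$, and let $\delta_0$ be the threshold of Sections~\ref{sec:holder}--\ref{sec:lip} for this $\Ld$. Theorem~\ref{thm:lip} gives the estimate near each point of $K\cap\Gamma$. Interior estimates and a covering argument complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:II}]
Let $\delta_1\le\delta_0$ be below the threshold for the given $\be$. If $U_\nu(x_0)<g(x_0)$, the estimate follows from Proposition~\ref{prop:detach}, \eqref{eq:chain}, and \eqref{eq:osc-u}, with $|\xi_0|\le C\cN$. The constants are uniform for such $x_0$ in a compact neighborhood of $K\cap\Gamma$ in $\Gamma$. The estimate therefore passes to limits of these points.
\end{proof}

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{An example with a discontinuous gradient}\label{sec:example}

Here $n=3$, the moduli are constant, $\al=1/2$, and $\be=1/4$. We consider a body that is compressed along the support, and we press it lightly onto the support on a small patch. However light the load, friction changes the gradient by a fixed amount somewhere near the patch. Theorem~\ref{mthm:III} is obtained by letting such patches accumulate.

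We use the following special case of the existence theorem in \cite{Jar83,EckJar98}.

\begin{theorem}\label{thm:existence}
Let $\varphi\in C_c^\infty(B_1')$ with $0\le\varphi\le1$. There is $\delta_*>0$ such that, for all $0<\delta<\delta_*$ and $f\in C^\infty(\overline{B_1^+};\R^3)$, problem \eqref{eq:strong} with $\Omega=B_1^+$, $\Gamma=B_1'$, $g=0$, and $\cF=\delta\varphi$ has a weak solution in $V_1$.
\end{theorem}

Any two fields in $C_c^\infty(B_1';\R^3)$ are the trace and the traction $-(\bC\D w)e_3$ of some $w\in C_c^\infty(B_1;\R^3)$. Indeed, one can take $a(x')+x_3\tilde a(x')$ times a cutoff in $x_3$, because the map $\tilde a\mapsto\bC(\tilde a\otimes e_3)e_3$ is invertible.

\begin{proof}[Proof of Theorem~\ref{mthm:III}]
We denote the constant friction coefficient by $\delta$, and fix $\varphi$ as above with $\varphi=1$ on $B_{3/4}'$. Choose $w_0,v_0\in C_c^\infty(B_1;\R^3)$ as follows. The field $w_0$ has trace $-\varphi x_1e_1$ and zero traction. The field $v_0$ has trace $a$ and traction $p_0e_3$, where $a_3\ge0$, $p_0\ge0$, $a_3p_0=0$, and
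$$
a=x_2e_2,\ \ p_0=1\ \text{ on }B_{1/4}',\qquad a_3\ge1\ \text{ for }1/3\le|x'|\le2/3.
$$
For $0<t\le1$, let $u=w_0+tv$ be a solution given by Theorem~\ref{thm:existence} with $f=-\cL(w_0+tv_0)$. The constants below are independent of $t$ and $\delta$, and the smallness conditions on $\delta$ are independent of $t$.

\medskip\noindent\emph{Step 1: the contact set.} Since $w_0$ has zero traction, the traction functional of $u$ is $t\cR$, where
$$
\cR(\phi)=\int_{B_1^+}\bC\D v:\D\phi+\cL v_0\cdot\phi=\int_{B_1^+}\bC\D(v-v_0):\D\phi+\int_{B_1'}p_0\phi_3 .
$$
As $u_3=tv_3$ on $B_1'$, the function $v$ satisfies \eqref{eq:sig} and \eqref{eq:cone} for this $\cR$. Take $\phi=v_0-v$ in \eqref{eq:admissible}. Since $\int_{B_1'}p_0\phi_3\le0$, Korn's inequality gives $\|\phi\|_{H^1}^2\le C\delta(1+\|\phi\|_{H^1})\|\phi\|_{H^1}$. Hence
\begin{equation}\label{eq:close}
\|v-v_0\|_{H^1(B_1^+)}\le C\delta.
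\end{equation}
Thus $v$ is an equilibrium and $u$ is a solution, with $N=I$, $\cB=0$, $G=0$, and a fixed $\Ld$. By Theorem~\ref{thm:holder} and \eqref{eq:close}, $|v-v_0|\le1/100$ on $B_{3/4}'$ for small $\delta$. In particular $v_3>0$, and so the traction vanishes, for $1/3<|x'|<2/3$.

For $y\in B_{1/8}'$, the mean pressure $P$ of the rescaled function $v^y$ from \eqref{eq:deskew} satisfies
\begin{equation}\label{eq:P-one}
|P(r)-1|\le C(r+\delta r^{-3/2}),
\end{equation}
by \eqref{eq:close}. If $v_3(y)>0$, Proposition~\ref{prop:detach} would give $|P(r)|\le Cr^\be$. This is impossible if we first fix $r$ small and then take $\delta$ small. Therefore $v_3=0$ on $B_{1/8}'$.

The continuous map $x'\mapsto(tv_1(x'),\,x_2-v_2(x'))$ sends the square $[-1/100,1/100]^2$ into itself. By Brouwer's theorem it has a fixed point $z$, and then $u'(z)=0$.

\medskip\noindent\emph{Step 2: a lower bound for the gradient.} We claim that
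\begin{equation}\label{eq:lower}
t\|\D v\|_{L^\infty(B_{1/8}^+)}\ge1/20.
\end{equation}
Suppose not. In this step we replace $u,v$ by $u^z,v^z$, and $\cR,p,P,A,b,q$ refer to the latter function. It satisfies \eqref{eq:contact} with $d=1/8$, and our assumption gives $|u'+x_1e_1|\le|x'|/20$ on $B_{1/8}'$. By convexity, for $0\le s\le1/2$,
$$
|u'+sx'|-|u'|\le2s\big(|u'+x'/2|-|u'|\big)\le-s\,h(x'),\qquad h(x')=2|x_1|-\tfrac65|x'|.
$$
The mean of $h$ over the unit circle is $4/\pi-6/5>0$. Test \eqref{eq:fric} for $u$ with a small positive multiple of $\omega_rx'$, and divide by $t$. Using \eqref{eq:p}, we obtain
$$
\cR(\omega_rx')\ge\delta\,p(\omega_rh)\ge c\delta P^+(r)-Cr^\be.
$$
By \eqref{eq:derivative} and \eqref{eq:table} with $T=\diag(I',0)$, it follows that
$$
r\frac{d}{dr}\tr A\le-c\delta P^+(r)+Cr^\be.
$$
Now consider
$$
\widehat P=-\la\tr A-(\la+2\mu)b=\frac{2\mu^2}{\la+3\mu}\tr A-(\la+2\mu)q.
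$$
Here $H=0$, so Lemma~\ref{lem:Pi} and \eqref{eq:E} give $|\widehat P-P|\le C(\delta P^++r^\be)$. In particular, $\widehat P\le2P^++Cr^\be$. With Theorem~\ref{thm:mono}(1), we get $r\,d\widehat P/dr\le-c\delta\widehat P+Cr^\be$. Integrating,
$$
\widehat P(r)\ge(r_1/r)^{c\delta}\big(\widehat P(r_1)-Cr_1^\be\big),\qquad0<r\le r_1\le1/8.
$$
By \eqref{eq:P-one}, the last factor is at least $1/2$ if we first fix $r_1$ small and then take $\delta$ small. So $\widehat P(r)\to\infty$ as $r\to0$. This contradicts the boundedness of $\D v$, and proves \eqref{eq:lower}.

\medskip\noindent\emph{Step 3: gluing.} We have $\cL v=\cL v_0$, and the traction of $v$ vanishes for $1/3<|x'|<2/3$. By linear theory, each derivative of $v$ is bounded independently of $t$ in $\{2/5\le|x|\le3/5,\ x_3\ge0\}$. Take $0\le\zeta\in C_c^\infty(B_{3/5})$ with $\zeta=1$ on $B_{2/5}$. The traction of $\zeta v$ equals that of $v$ on $B_{2/5}'$, and it is smooth outside $\overline{B_{1/3}'}$. We cancel this smooth part by adding a field in $C_c^\infty(B_1;\R^3)$ with zero trace. The resulting function $v_t$ has the following properties:
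\begin{itemize}
\item[-] it has compact support in $B_1^+\cup B_1'$, it equals $v$ in $B_{2/5}^+$, and $(v_t)_3\ge0$ on $B_1'$;
\item[-] its traction vanishes outside $\overline{B_{1/3}'}$;
\item[-] $\cL v_t$ is smooth up to $B_1'$, and $\|v_t\|_{H^1}+\|\cL v_t\|_{C^m}\le C_m$ for every $m$.
\end{itemize}

The linear field $\ell(x)=\big(-x_1,\,0,\,\frac{\la}{\la+2\mu}x_3\big)$ has zero traction, and its trace agrees with that of $w_0$ on $B_{3/4}'$. Let $y_k=2^{-k}e_2$, $\rho_k=2^{-k-2}$, and $t_k=2^{-k^2}$, and define
$$
U(x)=\ell(x)+\sum_{k\ge1}t_k\rho_k\,v_{t_k}\Big(\frac{x-y_k}{\rho_k}\Big).
$$
The balls $B_{\rho_k}(y_k)$ are disjoint and contained in $B_1$. The series converges in $H^1(B_1^+)$, and the series for $f=-\cL U$ converges in $C^m(\overline{B_1^+})$ for every $m$.

Since $\ell(y_k)=0$, the trace and the traction of $U$ on $B'_{2\rho_k/5}(y_k)$ are those of $\rho_ku((\cdot-y_k)/\rho_k)$, where $u$ is the solution with $t=t_k$. By Theorem~\ref{thm:lip} these tractions are uniformly bounded, so the boundary conditions in \eqref{eq:strong} hold almost everywhere on these discs, with $\cF=\delta$. On the rest of $B_1'$ the traction is zero and $U_3\ge0$, so they hold there as well. Thus $U$ is a weak solution.

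Finally, $\D U=\D\ell$ in $B_1^+\cap\{x_2<0\}$, while by \eqref{eq:lower}
$$
\|\D U-\D\ell\|_{L^\infty(B_{\rho_k}^+(y_k))}\ge1/20\quad\text{for every }k.
$$
Hence $\D U$ has no limit at the origin.
\end{proof}

\end{document}
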